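\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Fb}{\overline{F}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\rd}{\operatorname{rd}}
\newcommand{\supp}{\operatorname{supp}}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}
\newtheorem{mainth}{Theorem}
\newtheorem{maincoro}{Corollary}
\theoremstyle{definition}
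\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{fact}{Fact}[section]

\begin{document}

\title[Energy of pullbacks and wild ramification]{Energy of pullbacks, wild ramification and growth of discriminants in postcritically finite dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a postcritically finite endomorphism of a smooth projective variety over a number field, and suppose that $f$ is polarized or, more generally, int-amplified. We prove that the iterated preimages of any point off the postcritical set generate a field which is deeply ramified at some prime. For these maps this settles, in all dimensions, the wild ramification conjecture of Bridy, Ingram, Jones, Juul, Levy, Manes, Rubinstein-Salzedo and Silverman. On the projective line we also find the exact rate. For any rational function and any finite place, the mean valuation of the different of the $n$-th preimage fields is asymptotically $n$ times the negative part of the Lyapunov exponent. Both proofs start from Okuyama's computation of the Fekete energy of pullbacks.
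\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $k$ be a number field. For each place $v$ of $k$ we fix an embedding $\Qb\to\bC_v$, let $|\cdot|_v$ extend the usual real or $p$-adic absolute value, and put $\nu_v:=[k_v:\bQ_v]/[k:\bQ]$. If $v$ lies over a prime $p$ and $M\supset k$ is a number field with closure $M_v$ in $\bC_v$, we measure the different by
\[
\delta_v(M):=-\log|\mathfrak d_{M_v/\bQ_p}|_v .
\]
For an algebraic point $y$ we write $\delta_v(y):=\delta_v(k(y))$. The root discriminant of $M$ is denoted by $\rd(M)$.

Let $X\subset\bP^r$ be a smooth, geometrically irreducible projective variety over $k$ of dimension $N\ge1$, and let $f$ be a finite endomorphism of $X$ over $k$ of topological degree $d>1$. The pullbacks of a point $a\in X(k)$ generate an increasing sequence of Galois extensions
\[
k_n:=k(f^{-n}(a)),\qquad k_\infty:=\bigcup_nk_n .
\]

\begin{definition}
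The map $f$ is \emph{postcritically finite} if there is a non-empty Zariski open $W\subset X$ such that $f^{-1}(W)\subset W$ and $f$ is \'etale over $W$. It is \emph{int-amplified} \cite{Meng} if $f^*H-H$ is ample for some ample divisor $H$. The field $k_\infty$ is \emph{deeply ramified at} $v$ if $\delta_v(k_n)\to\infty$.
\end{definition}

Polarized endomorphisms, and in particular all endomorphisms of $\bP^N$ with $d>1$, are int-amplified. Deep ramification means that no upper ramification group at $v$ is trivial \cite{CG}. It forces the wild inertia group to be infinite.

If $f$ is postcritically finite and $a\in W(k)$, then only finitely many primes ramify in $k_\infty$. This is due to Aitken, Hajir and Maire \cite{AHM} for polynomials, to Cullinan and Hajir \cite{CH} for rational functions, and to Bridy et al.\ \cite{Bridy} in general. A tame example would be an explicit tower of bounded root discriminant, and the search for one began in \cite{AHM}. Conjecture 6 of \cite{Bridy} predicts that there is none: \emph{some prime is always wildly ramified in $k_\infty$.}

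Apart from maps that come from algebraic groups, the earlier results we know of concern $X=\bP^1$. Sing \cite{Sing} treated postcritically finite polynomials of prime power degree, and Feiner \cite{Feiner} those with potential good reduction at a prime dividing $d$. Hamblen and Jones \cite{HJ} treated several families for which a finite extension of $k_\infty$ contains all $p$-power roots of unity. Barcau and Pa\c sol \cite{BP} showed that, for a monic $p$-integral polynomial with inseparable reduction, each backward orbit generates an unramified or a deeply ramified extension.

Fix an adelic metric on the canonical bundle $K_X$. Let $J_{v,n}$ be the $v$-adic norm of $\det\dd f^n$, and put $J_v:=J_{v,1}$. Our basic quantity is the \emph{energy}
\begin{equation}\label{eq:energy}
\cE_v(n):=\frac1{d^n}\sum_{y\in f^{-n}(a)}\log J_{v,n}(y).
\end{equation}
On $\bP^1$ we use the chordal metric $[\cdot,\cdot]_v$, so that $J_v$ is the chordal derivative $f^\#$. Then \eqref{eq:energy} is, up to a bounded term, $d^n$ times the Fekete energy of $f^{-n}(a)$ studied by Okuyama. Let $\mu_{f,v}$ be the equilibrium measure and $L_v:=\int\log f^\#\,\dd\mu_{f,v}$ the Lyapunov exponent.

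\begin{theorem}[{cf.\ \cite[\S3]{Okuyama}}]\label{th:Ok}
Let $X=\bP^1$. Uniformly in $n\in\bN$ and $x\in\bP^1(\bC_v)$,
\begin{equation}\label{eq:Ok}
\frac1{d^n}\sum_{y\in f^{-n}(x)}\log(f^n)^\#(y)=nL_v-\Pi_n(x)+O(1),
\end{equation}
where
\[
\Pi_n(x):=\sum_{j=1}^n\sum_{c}\frac1{d^j}\log\frac1{[f^j(c),x]_v}\in[0,\infty]
\]
and $c$ runs over the critical points. Preimages and critical points are counted with multiplicity.
\end{theorem}

In \cite{Okuyama} this computation yields rates of equidistribution. We use it to detect ramification. If the critical orbits stay away from $a$, the energy lives at finitely many places. It is large and positive at the archimedean ones, so the product formula makes it large and negative at a finite one. This part of the argument works in any dimension. The difficulty is that the energy measures the discriminant of a configuration of points, which can be much larger than that of the field they generate. The same gap, between an order and the maximal order, was pointed out in \cite[\S1]{AHM}. Our first principal result closes it.

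\begin{mainth}\label{th:deep}
Let $f$ be an int-amplified postcritically finite endomorphism of $X$, and let $a\in W(k)$. Then there is a finite place $v$ with $\liminf_n\cE_v(n)/n<0$, and $k_\infty$ is deeply ramified at every such place. In particular $k_\infty/k$ is wildly ramified and $\rd(k_n)\to\infty$.
\end{mainth}

\begin{remark}
The conjecture in \cite{Bridy} needs some hypothesis on $f$, since it fails for automorphisms. We do not treat endomorphisms with $d>1$ that are not int-amplified, nor base fields other than number fields. We also do not claim that $v$ divides $d$.
\end{remark}

On the line, the energy determines the rate of growth exactly, whether or not $f$ is postcritically finite. This is our second principal result.

\begin{mainth}\label{th:rate}
Let $f\in k(z)$ have degree $d>1$, and let $a\in\bP^1(k)$ not be a critical value of any iterate of $f$. Then for every finite place $v$,
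\[
\lim_{n\to\infty}\frac1{nd^n}\sum_{y\in f^{-n}(a)}\delta_v(y)=\max\{0,-L_v\}.
\]
\end{mainth}

\begin{maincoro}\label{th:rd}
If moreover $f$ is postcritically finite, then
\[
\lim_{n\to\infty}\frac1{nd^n}\sum_{y\in f^{-n}(a)}\log\rd(k(y))
=\Lambda(f):=\sum_{v\nmid\infty}\nu_v\max\{0,-L_v\}.
\]
We have $\Lambda(f)\ge\frac12\log d$, with equality exactly for Latt\`es maps, and $\Lambda(f)=\log d$ for polynomials.
\end{maincoro}

For example, if $f$ is a postcritically finite polynomial and every $f^n(z)-a$ is irreducible, then a root of $f^n(z)-a$ generates a field of root discriminant $d^{n+o(n)}$.

The passage from derivatives to differents rests on one local statement. Fix a finite place $v$ over $p$, and identify $\bC_v$ with $\bC_p$.

\begin{definition}
Let $\cO_{\Qb}$ be the valuation ring of $|\cdot|_v$ in $\Qb$. For $y\in X(\Qb)$, let $o(y)$ be the maximum of $-\log|\operatorname{Ann}(\dd z)|$, where $z$ runs over the $v$-integral ratios of homogeneous coordinates of $y$ and $\dd z\in\Omega_{\cO_{\Qb}/\bZ}$. Since the different annihilates differentials,
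\begin{equation}\label{eq:odelta}
o(y)\le\delta_v(y).
\end{equation}

A \emph{disc} of radius $\rho$ in $X$ is a map $\gamma:\{|t|<\rho\}\to X(\bC_p)$ given by power series bounded by $1$ in a standard affine chart of $\bP^r$. For a disc or an analytic germ, $\|\gamma'(t)\|$ is the maximum norm of the derivative in a standard chart where $\gamma(t)$ is integral. For a form $G$, put $\|G(x)\|:=|G(x)|/\max_b|x_b|^{\deg G}$. A sequence $(\gamma_i)$ of discs of radius $1$ is \emph{generic} if
\[
\liminf_{i\to\infty}\,\inf_t\|G(\gamma_i(t))\|>0
\]
for every form $G$ over $\Qb$ that does not vanish identically on $X$.
\end{definition}

\begin{proposition}\label{th:local}
Let $m,A\in\bN$, and let $(\gamma_i)$ be a generic sequence of discs. Suppose that each $\gamma_i$ passes through a point $x_i\in X(\Qb)$ such that $o(y)\le A\log p$ for every $y\in f^{-m}(x_i)$. Then any analytic germs $\tilde\gamma_i$ at $0$ with $f^m\circ\tilde\gamma_i=\gamma_i$ satisfy
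\[
\limsup_{i\to\infty}\|\tilde\gamma_i'(0)\|\le p^{A+3N+10}.
\]
\end{proposition}

The point is that the bound is independent of $m$.

\begin{remark}
We use several ideas from elsewhere. Measuring ramification by differentials is due to Fontaine \cite{Fontaine}. Lemma \ref{th:Gauss} is a form of the non-splitting of the Faltings extension, in the manner of Tate \cite{Tate} and Hyodo \cite{Hyodo}; see He \cite{He} for general valued fields. The count of inverse branches in Lemma \ref{th:avoid} follows Briend and Duval \cite{BD}, and the distortion bound in Lemma \ref{th:energy} is close to Ueda's normality theorem \cite{Ueda}. Lemma \ref{th:LLN} is a non-archimedean version of \cite{HT}. The deformation of a uniformizer in Lemma \ref{th:upper} goes back to Krasner and Deligne \cite{Deligne}.
\end{remark}

Section \ref{sec:facts} collects the results that we quote. Theorems \ref{th:deep} and \ref{th:rate} and Corollary \ref{th:rd} are deduced from Proposition \ref{th:local} in Section \ref{sec:proof}. The proposition is proved in Section \ref{sec:local}.

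\section{Background}\label{sec:facts}

All absolute values are real valued. For an algebraically closed valued field $E$ extending $(\Qb,|\cdot|_v)$, let $\cO_E$ be its valuation ring and put $\Omega_E:=\Omega_{\cO_E/\bZ}$. Fix compatible primitive $p^e$-th roots of unity $\zeta_e$.

\begin{fact}\label{th:Fontaine}
Put $\mathfrak a:=(\zeta_1-1)^{-1}\cO_E\subset p^{-1}\cO_E$. The rule
\[
b/p^e\mapsto b\,\dd\zeta_e/\zeta_e\qquad(b\in\cO_E)
\]
identifies $E/\mathfrak a$ with the torsion of $\Omega_E$, which is the kernel of $\Omega_E\to\Omega_{E/\bQ}$. For $E=\Qb$ this is Fontaine's theorem \cite{Fontaine}. The general case follows because the cotangent complex of $\cO_E$ over $\cO_{\Qb}$ has vanishing $H_1$ and torsion-free $H_0$ \cite[Theorems 6.5.8, 6.5.20]{GR}; see also \cite[\S5]{He}.
\end{fact}

\begin{fact}[{\cite{Ax}}]\label{th:Ax}
Let $M$ be a henselian valued field extending $(\bQ,|\cdot|_p)$. If $x\in\overline M$ satisfies $|\sigma x-x|\le\Delta$ for every $\sigma\in\operatorname{Gal}(\overline M/M)$, then $|x-x'|\le p^2\Delta$ for some $x'\in M$.
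\end{fact}

\begin{fact}[{\cite{DR}, \cite[\S2]{Lut}}]\label{th:DR}
There is $b_0=b_0(d,p)>0$ such that every finite \'etale cover of degree $d$ of a disc of radius $\rho$ over $\bC_p$ is trivial over the concentric disc of radius $b_0\rho$.
\end{fact}

\begin{lemma}\label{th:amplified}
Let $f$ be int-amplified. There is $\lambda>1$ such that, for every real N\'eron--Severi class $\beta$,
\[
\beta_n:=(f^*)^{-n}\beta=d^{-n}f^n_*\beta=O(\lambda^{-n}).
\]
Moreover, every Weil height on $X$ is bounded on $\bigcup_nf^{-n}(a)$.
\end{lemma}

\begin{proof}
Choose a rational $\lambda>1$ with $f^*H-\lambda H$ ample. The operator $f^*$ and its inverse preserve the nef cone. In the order defined by this cone we get $0\le(f^*)^{-n}H\le\lambda^{-n}H$, and $-cH\le\beta\le cH$ for some $c$. This gives the first claim. The second follows from $h_H\circ f\ge\lambda h_H-O(1)$, since $h_H$ dominates every other height.
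\end{proof}

Now let $X=\bP^1$. For finite $v$, let $\sP^1$ be the Berkovich line over $\bC_p$. It is compact and metrizable, and $f^\#$ extends continuously to it.

\begin{fact}[{\cite[Theorems A and B, \S2]{FRL}}]\label{th:FRL}
The support of $\mu_{f,v}$ is the Berkovich Julia set. If a probability measure $\nu$ gives no mass to the exceptional points of $f$, then $d^{-n}(f^n)^*\nu\to\mu_{f,v}$. The fixed points of $f^n$, counted with multiplicity, equidistribute towards $\mu_{f,v}$. A Fatou component containing an attracting periodic point is its immediate basin.
\end{fact}

We recall how Theorem \ref{th:Ok} is obtained. Let $g_f$ be the dynamical Green function, which is bounded, and put $\Phi_f(z,w):=\log[z,w]_v-g_f(z)-g_f(w)$. Lemmas 3.1 and 3.6 of \cite{Okuyama} give
\begin{gather*}
\sum_{y\in f^{-j}(x)}\Phi_f(c,y)=\Phi_f(f^j(c),x),\\
\log f^\#(z)=L_v+\sum_c\Phi_f(z,c)+2g_f(f(z))-2g_f(z).
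\end{gather*}
The constant $L_v$ is identified by integrating against $\mu_{f,v}$. Summing the second formula along orbits and inserting the first gives \eqref{eq:Ok}.

\begin{fact}\label{th:Silverman}
For $a$ as in Theorem \ref{th:rate}, $\Pi_n(a)=o(n)$. Indeed, the contribution of a preperiodic critical point is bounded. For a wandering one, $d^{-j}\log[f^j(c),a]_v\to0$ by \cite[Theorem E]{Silverman}.
\end{fact}

\section{Proof of Theorems \ref{th:deep} and \ref{th:rate}}\label{sec:proof}

Throughout, $(y_n)$ is a random backward orbit: $y_0=a$, and $y_{n+1}$ is uniform in $f^{-1}(y_n)$, counted with multiplicity. We write $\Pr$ and $\Ex$ for probability and expectation, with a subscript $x$ if the orbit starts at $x$ instead. Thus $\cE_v(n)=\Ex\log J_{v,n}(y_n)$. Until Theorem \ref{th:deep} is proved, we assume its hypotheses.

\begin{lemma}\label{th:energy}
{\rm(i)} $\sum_v\nu_v\cE_v(n)=O(1)$.

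{\rm(ii)} For all $v$ outside a finite set independent of $n$, we have $\cE_v(n)=0$ and $\delta_v(k_n)=0$.

{\rm(iii)} If $v$ is archimedean, then $\cE_v(n)\ge\frac n2\log d-O(1)$.
\end{lemma}

\begin{proof}
(i) For $y\in f^{-n}(a)$, the map $\det\dd f^n$ is an isomorphism between the fibres of $K_X$ at $a$ and at $y$. By the product formula, the sum is $\pm(h_{K_X}(a)-\Ex h_{K_X}(y_n))$. This is bounded by Lemma \ref{th:amplified}.

(ii) The closed set $Z:=X\setminus W$ contains the branch loc of $f$ and satisfies $f(Z)\subset Z$. For almost all $v$ the following hold: $v$ is unramified over $\bQ$; the variety $X$, the metric and $f$ have good reduction; the two properties of $Z$ persist modulo $v$; and $a$ does not reduce into $Z$. Then no $y_n$ reduces into $Z$, so $f$ is \'etale at the reduction of each $y_{n+1}$.

(iii) Choose smooth closed forms $\omega(\beta)$ representing the classes $\beta$, and smooth functions $g(\beta)$, both linear in $\beta$, with $f^*\omega(\beta)=\omega(f^*\beta)+\dd\dd^cg(\beta)$. Then
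\[
\omega(\beta)=(f^n)^*\omega(\beta_n)-\dd\dd^c\sum_{j=1}^ng(\beta_j)\circ f^{j-1},
\]
and the last sum is uniformly bounded by Lemma \ref{th:amplified}.

Fix a coordinate ball $B\Subset W(\bC)$ centred at $a$, and let $\psi$ be one of the $d^n$ inverse branches of $f^n$ on $B$. Taking $\beta=c_1(K_X)$, we see that the pullback by $\psi$ of the curvature of $K_X$ has a potential on $B$ bounded independently of $n$ and $\psi$. Hence $\log\|\det\dd\psi\|$ differs from a pluriharmonic function by a uniformly bounded one. The submean inequality gives
\[
\|\det\dd\psi(a)\|^2\le C\operatorname{vol}\psi(B).
\]
The sets $\psi(B)$ are disjoint, so $\sum_{y\in f^{-n}(a)}J_{v,n}(y)^{-2}\le C\operatorname{vol}X$. Jensen's inequality gives (iii).
\end{proof}

By Lemma \ref{th:energy}, some finite place $v$ satisfies $\liminf_n\cE_v(n)/n<0$. Fix any such $v$.

Let $\ell\subset X$ be a curve that is smooth at $a$. Let $\phi_0$ be an injective disc of radius $\rho_0=1$ in $\ell\cap W$ with $\phi_0(0)=a$ and $\phi_0'(0)\ne0$. Let $\phi_n$ be the germ with $\phi_n(0)=y_n$ and $f^n\circ\phi_n=\phi_0$. Let $\rho_n$ be the largest radius $\le\rho_{n-1}$ on which $\phi_n$ is a disc, and put $R_n:=-\log\rho_n$. From now on $\phi_n$ denotes this disc. It lies in $W$, and $R_n\ge\log\|\phi_n'(0)\|$.

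Apply this to $N$ curves with independent tangents at $a$. Up to a constant, $J_{v,n}(y_n)^{-1}$ is at most the product of the $N$ numbers $\|\phi_n'(0)\|$. So we may fix $\ell$ and $\kappa>0$ such that
\begin{equation}\label{eq:drift}
\Ex R_n\ge\kappa n\quad\text{for infinitely many }n.
\end{equation}

\begin{lemma}\label{th:lift}
There is $C_1>0$ such that always $0\le R_{n+1}-R_n\le C_1$. Moreover, for all $\eta,\epsilon>0$ there is $b>0$ with the following property. If $R_{n+1}-R_n\ge\eta$ and $J_v(y_{n+1})\ge\epsilon$, then $\|\phi_n'(t)\|\ge b/\rho_n$ for some $|t|<\rho_n$.
\end{lemma}

\begin{proof}
By Fact \ref{th:DR}, $\phi_{n+1}$ extends to an analytic map into $X$ on $|t|<b_0\rho_n$. The Chow form of the fibre $f^{-1}(x)$ is a morphism in $x$, so it is Lipschitz for the chordal metrics. Hence there is a constant $b_1\in(0,b_0)$ such that the reduction of $f^{-1}(x)$ is constant on chordal balls of radius $b_1$. By the Schwarz lemma, $\phi_n$ maps $\{|t|<b_1\rho_n\}$ into such a ball. On this set the reductions of the points $\phi_{n+1}(t)$ are therefore finite in number.

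Choose an integral linear form whose reduction vanishes at none of them. The homogeneous coordinates of $\phi_{n+1}$, divided by this form, are power series bounded by $1$. Such series have constant reduction on an open disc. Thus $\rho_{n+1}\ge b_1\rho_n$.

For the second claim, apply Hensel's lemma on the compact set $\{J_v\ge\epsilon\}$ of the analytification of $X$, where $f$ is \'etale. It gives $b_2=b_2(\epsilon)>0$ such that, if $J_v(y)\ge\epsilon$, every disc centred at $f(y)$ with image of diameter $<b_2$ lifts to a disc of the same radius centred at $y$. Write $\phi_n=y_n+\sum_{i\ge1}c_it^i$ in a chart. Since $\rho_{n+1}<e^{-\eta/2}\rho_n$, we get
\[
b_2\le\sup_i\|c_i\|\rho_n^ie^{-i\eta/2}
\le\Bigl(\sup_i\,ie^{-i\eta/2}\Bigr)\sup_i\|ic_i\|\rho_n^i,
\]
using $|i|_v\ge1/i$. The last supremum equals $\rho_n\sup_t\|\phi_n'(t)\|$.
\end{proof}

\begin{lemma}\label{th:avoid}
Let $G$ be a form over $\Qb$ that does not vanish identically on $X$, and let $\eta>0$. There is $c>0$ such that, for all large $n$,
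\[
\Pr\bigl(\inf_t\|G(\phi_n(t))\|\ge c\bigr)\ge1-\eta.
\]
\end{lemma}

\begin{proof}
Multiplying $G$ by its conjugates, we may assume that it is defined over $k$. Since $f^n$ is \'etale over $a$, the number of zeros of $G$ in $f^{-n}(a)$ is at most the multiplicity at $a$ of the divisor $f^n_*\operatorname{div}G$. This is at most the degree of that divisor, which is $O(d^n\lambda^{-n})$ by Lemma \ref{th:amplified}.

The $d^n$ possible discs $\phi_n$ are pairwise disjoint. Indeed, $\phi_0$ is injective, and two lifts of $\phi_0$ that agree at one parameter agree everywhere. These discs lie on the curve $f^{-n}(\ell)$, whose degree is $O(d^n\lambda^{-n})$ by the projection formula and Lemma \ref{th:amplified}. If $G(y_n)\ne0$, then $\phi_n$ lies on a component on which $G$ does not vanish identically. By B\'ezout's theorem, $G\circ\phi_n$ therefore has no zero with probability $1-O(\lambda^{-n})$. In that case $\|G\circ\phi_n\|$ is constant.

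It remains to bound $\|G(y_n)\|$ from below. Apply the product formula to the Galois stable set $\{y\in f^{-n}(a):G(y)\ne0\}$. Its points have bounded height. At each place $\log\|G\|$ is bounded above, and at almost all places the bound is $0$. Hence the expectation of $|\log\|G(y_n)\||$ on the event $G(y_n)\neq0$ is bounded independently of $n$. Markov's inequality concludes.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{th:deep}$]
The sequence $\delta_v(k_n)$ is non-decreasing. Suppose that it is bounded by $A\log p$, with $A\in\bN$. By \eqref{eq:odelta}, $o(y)\le A\log p$ for every iterated preimage $y$ of $a$.

Put $\eta:=\kappa/4$ and $\theta:=\kappa/(4C_1)$. The section $\det\dd f$ divides some non-zero form $G$ on $X$, so that $\|G\|\le CJ_v$. By Lemma \ref{th:avoid}, there is $\epsilon>0$ with $\Pr(J_v(y_n)<\epsilon)\le\theta$ for all large $n$. Let $b$ be given by Lemma \ref{th:lift}.

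Call a time $i$ \emph{active} if $R_{i+1}-R_i\ge\eta$ and $J_v(y_{i+1})\ge\epsilon$. Let $q_n$ be the number of active times $i<n$. Then
\[
\Ex R_n\le C_1\Ex q_n+\eta n+C_1\theta n+O(1).
\]
So \eqref{eq:drift} gives $\Ex q_n\ge\theta n$ for infinitely many $n$.

Choose $l\in\bN$ with $be^{l\eta}/2>p^{A+3N+10}$, and an integer $m\ge2l/\theta$. Let $\cA_j$ be the event that $R_i-R_j\ge l\eta$ for some active $i\in(j,j+m]$. If $i_1<i_2<\cdots$ are the active times below $n$, then $R_{i_{h+l}}-R_{i_h}\ge l\eta$. The gaps $i_{h+l}-i_h$ have sum at most $ln$, so at most $ln/m$ of them exceed $m$. Thus $\cA_j$ holds for at least $q_n-l-\theta n/2$ indices $j<n$. It follows that $\Pr(\cA_j)\ge\theta/4$ for infinitely many $j$.

Enumerate the forms over $\Qb$ that do not vanish identically on $X$ as $G_1,G_2,\dots$. Let $c_h$ be the constant of Lemma \ref{th:avoid} for $G_h$, with error probability $2^{-h}\theta/8$. For each $q\in\bN$ we can then choose a large $j$ and a backward orbit in $\cA_j$ such that $\|G_h\circ\phi_j\|\ge c_h$ for all $h\le q$.

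Let $i$ be an active time furnished by $\cA_j$. Choose $|t_0|<\rho_i$ with $\|\phi_i'(t_0)\|\ge b/\rho_i$, and $\tau\in\bC_p$ with $\max\{|t_0|,\rho_j/2\}<|\tau|\le\rho_j$. Put
\[
\gamma_q(t):=\phi_j(t_0+\tau t),\qquad\tilde\gamma_q(t):=\phi_i(t_0+\tau t).
\]
The sequence $(\gamma_q)$ is generic, and $\gamma_q$ passes through the iterated preimage $y_j$ of $a$. We have $f^{i-j}\circ\tilde\gamma_q=\gamma_q$ and $\|\tilde\gamma_q'(0)\|\ge be^{l\eta}/2$. Along a subsequence $i-j$ is constant, and this contradicts Proposition \ref{th:local}.

Hence $\delta_v(k_n)\to\infty$. Since $k_n/k$ is Galois, $\log\rd(k_n)\ge\nu_v\delta_v(k_n)$, which gives the last assertion.
\end{proof}

From now on, let $f$, $a$ and $v$ be as in Theorem \ref{th:rate}. Write $L:=L_v$, $\mu:=\mu_{f,v}$ and $K:=k_v$, and put
\[
s_n:=-\log f^\#(y_n),\qquad S_n:=s_1+\dots+s_n .
\]
There is $C_2>0$ with $s_n\ge-C_2$. Since $\Pi_n\ge0$, Theorem \ref{th:Ok} gives
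\begin{equation}\label{eq:uniform}
\Ex_xS_n\ge-nL-C_3\quad\text{for all }x\text{ and }n.
\end{equation}
Together with Fact \ref{th:Silverman}, it also gives
\begin{equation}\label{eq:mean}
\Ex S_n=-nL+o(n).
\end{equation}

For $y\in\bP^1(\Qb)$, let $u$ be one of $y$, $1/y$ which is integral. Write $u_n$ for this coordinate of $y_n$. In these coordinates $f=P_0/P_1$ with $P_0,P_1\in\cO_K[Z]$, obtained from one normalized homogeneous lift. If $r_0\in(0,1]$ is the absolute value of its resultant, then
\begin{equation}\label{eq:chart}
\begin{gathered}
P_0(u_n)=u_{n-1}P_1(u_n),\qquad|P_1(u_n)|\ge r_0,\\
|P_0'(u_n)-u_{n-1}P_1'(u_n)|=|P_1(u_n)|e^{-s_n}.
\end{gathered}
\end{equation}

\begin{lemma}\label{th:LLN}
Almost surely, $\frac1n\sum_{j\le n}\varphi(y_j)\to\int\varphi\,\dd\mu$ for every continuous function $\varphi$ on $\sP^1$.
\end{lemma}

\begin{proof}
The variables $\varphi(y_{j+1})-d^{-1}(f_*\varphi)(y_j)$ are bounded martingale differences, so their averages tend to $0$ almost surely. Apply this to a countable dense set of functions $\varphi$. Almost surely, every limit $\nu$ of the empirical measures satisfies $f^*\nu=d\,\nu$. The exceptional set has a forward invariant neighbourhood that omits $a$, and hence omits every $y_j$. So $\nu=\mu$ by Fact \ref{th:FRL}.
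\end{proof}

\begin{lemma}\label{th:lower}
If $L<0$, then almost surely $\liminf_n\delta_v(y_n)/n\ge-L$.
\end{lemma}

\begin{proof}
We first show that $\supp\mu$ contains a non-classical point $\xi$. Otherwise the Fatou set is connected, so there is at most one attracting periodic point. The sum of $\log f^\#$ over any other cycle is non-negative. Equidistribution of periodic points then gives $\int\max\{\log f^\#,-B\}\,\dd\mu\ge0$ for every $B$, which contradicts $L<0$.

Next we claim that for every $A\in\bN$ there are $m\in\bN$ and a neighbourhood $V$ of $\xi$ such that
\begin{equation}\label{eq:start}
\max_{y\in f^{-m}(x)}o(y)>A\log p\quad\text{for every }x\in V\cap\bP^1(\Qb).
\end{equation}
Fix $c\in\bC_p$ with $0<|c|<\min\{1,\operatorname{diam}\xi\}$. If the claim fails for $m$, take points $x_i\to\xi$ violating it, and put $\gamma_i(t):=x_i+ct$. For each $z\in\Qb$ we have $\lim_i|x_i-z|\ge\operatorname{diam}\xi$, and $(x_i)$ is eventually bounded. So $(\gamma_i)$ is generic, and $\liminf_i\|\gamma_i'(0)\|\ge c'>0$ with $c'$ independent of $m$. By \eqref{eq:uniform}, each $x_i$ has a preimage under $f^m$ at which $(f^m)^\#\le e^{mL+C_3}$. For large $i$ this preimage is not critical. Lifting $\gamma_i$ through it and applying Proposition \ref{th:local}, we get $c'e^{-mL-C_3}\le p^{A+13}$. This fails for large $m$, which proves the claim.

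Now differentiate the first relation of \eqref{eq:chart} in $\Omega_{\Qb}\cong\Qb/\mathfrak a$. The differentials of the coefficients of $P_0$ and $P_1$, which we may take in $k$, are killed by $\mathfrak d_{K/\bQ_p}$. With $C_4:=\delta_v(k)-\log r_0$, we obtain
\begin{equation}\label{eq:chain}
o(y_{n-1})>C_4\quad\Longrightarrow\quad o(y_n)=o(y_{n-1})+s_n .
\end{equation}

We also claim that there is $C_5$ such that
\begin{equation}\label{eq:survive}
\Pr\nolimits_x\bigl(\inf_nS_n\ge-C_5\bigr)\ge1/2\quad\text{for every }x.
\end{equation}
By \eqref{eq:uniform}, choose $m'$ with $\Ex_xS_{m'}\ge1$ for all $x$, and put $B:=d^{m'}(1+m'C_2)$. Then $\Ex_x\min\{S_{m'},B\}\ge1$ as well, because an outcome at which the truncation acts has probability at least $d^{-m'}$. Put $Y_h:=\min\{S_{hm'}-S_{(h-1)m'},B\}$. From $|Y_h|\le B$ and $e^{-t}\le1-t+t^2$ for $|t|\le1$, we see that $\exp(-B^{-2}\sum_{i\le h}Y_i)$ is a supermartingale. The maximal inequality gives \eqref{eq:survive} with $C_5=B^2\log2+m'C_2$.

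Choose $A$ with $A\log p>C_4+C_5$, and take $m$ and $V$ from \eqref{eq:start}. Let $\cA$ be the event that $o(y_n)>C_4$ for all large $n$. By \eqref{eq:start}, \eqref{eq:chain} and \eqref{eq:survive},
\[
\Pr(\cA\mid y_0,\dots,y_n)\ge d^{-m}/2\quad\text{whenever }y_n\in V.
\]
By Lemma \ref{th:LLN}, almost surely $y_n\in V$ infinitely often. L\'evy's zero--one law therefore gives $\Pr(\cA)=1$. On $\cA$, the difference $o(y_n)-S_n$ is eventually constant. Lemma \ref{th:LLN}, applied to the truncations $\min\{-\log f^\#,B\}$, gives $\liminf S_n/n\ge-L$. We conclude by \eqref{eq:odelta}.
\end{proof}

\begin{lemma}\label{th:upper}
There is $C_6$ such that, along every backward orbit of $a$,
\[
\delta_v(y_n)\le C_6+\max_{0\le i\le j\le n}(S_j-S_i)+\max_{1\le j\le n}\max\{s_j,0\}.
\]
\end{lemma}

\begin{proof}
Let $M:=K(y_n)$, and let $M_0$ be its maximal subextension unramified over $K$. We may assume that $M\ne M_0$. Let $\pi$ be a uniformizer of $M$, with minimal polynomial $Q$ over $M_0$. Put $\epsilon:=|Q'(\pi)|=|\mathfrak d_{M/K}|$. Let $\sigma$ be an $M_0$-embedding of $M$ such that $\sigma\pi\ne\pi$ is a root of $Q$ nearest to $\pi$. On the disc $\Delta:=\{T\in\bC_p:|T-\pi|\le|\sigma\pi-\pi|\}$ we have $|Q|\le\epsilon$.

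Write $u_j=U_j(\pi)$ with $U_j\in\cO_{M_0}[T]$ and $U_0$ constant. Put $h_j:=P_0-u_{j-1}P_1$. The polynomial $P_0(U_j)-U_{j-1}P_1(U_j)$ is divisible by $Q$ in $\cO_{M_0}[T]$. Hence on $\Delta$,
\begin{equation}\label{eq:pseudo}
|h_j(U_j)|\le\max\{\epsilon,\,|U_{j-1}-u_{j-1}|\,|P_1(U_j)|\}.
\end{equation}
Put $r_j:=r_0\min\{1,e^{-s_j}\}$. By \eqref{eq:chart} and Taylor's formula, if $|Z-u_j|<r_j$ then
\begin{equation}\label{eq:Taylor}
|P_1(Z)|=|P_1(u_j)|,\qquad|h_j(Z)|=|P_1(u_j)|e^{-s_j}|Z-u_j|.
\end{equation}
Define $\eta_0:=0$ and $\eta_j:=e^{s_j}\max\{\epsilon/r_0,\eta_{j-1}\}$, so that $\eta_j=(\epsilon/r_0)\max_{i<j}e^{S_j-S_i}$.

Suppose that $\eta_j<r_j$ for all $1\le j\le n$. We show by induction that $|U_j-u_j|\le\eta_j$ on $\Delta$ and that $\sigma u_j=u_j$. The set $U_j(\Delta)$ is a disc centred at $u_j$. If its radius exceeded $\eta_j$, it would contain a point $Z$ with $\eta_j<|Z-u_j|<r_j$, contradicting \eqref{eq:pseudo} and \eqref{eq:Taylor}. So $\sigma u_j=U_j(\sigma\pi)$ satisfies $|\sigma u_j-u_j|<r_j$. It is a root of $h_j$, because $\sigma u_{j-1}=u_{j-1}$. By \eqref{eq:Taylor}, it equals $u_j$.

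Thus $\sigma$ fixes $y_n$, and hence $\pi$, which is absurd. So $\eta_j\ge r_j$ for some $j$. This is the assertion, with $C_6=\delta_v(k)-2\log r_0$.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{th:rate}$]
Since $\delta_v\ge0$, Lemma \ref{th:lower} and Fatou's lemma give
\[
\liminf_n\Ex\,\delta_v(y_n)/n\ge\max\{0,-L\}.
\]
For $B>0$, put $S_n^B:=\sum_{j\le n}\min\{s_j,B\}$ and $\chi_B:=\int\min\{-\log f^\#,B\}\,\dd\mu$. By Lemma \ref{th:upper},
\[
\delta_v(y_n)\le C_6+B+\max_{i\le j\le n}(S^B_j-S^B_i)+2(S_n-S^B_n).
\]
By Lemma \ref{th:LLN}, $S^B_n/n\to\chi_B$ almost surely and boundedly. So the maximum, divided by $n$, tends to $\max\{0,\chi_B\}$. With \eqref{eq:mean}, we obtain
\[
\limsup_n\Ex\,\delta_v(y_n)/n\le\max\{0,\chi_B\}+2(-L-\chi_B).
\]
Finally, $\chi_B\to-L$ as $B\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary $\ref{th:rd}$]
Since $f^{-n}(a)$ is Galois stable,
\[
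\Ex\log\rd(k(y_n))=\sum_{v\nmid\infty}\nu_v\Ex\,\delta_v(y_n).
\]
By Lemma \ref{th:energy}(ii), only a fixed finite set of places contributes. So the limit formula follows from Theorem \ref{th:rate}.

Theorem \ref{th:Ok} gives $\cE_v(n)=nL_v+O(1)$ at every place. By Lemma \ref{th:energy}, $\sum_v\nu_vL_v=0$, and $L_v\ge\frac12\log d$ for archimedean $v$. Therefore
\[
\Lambda(f)=\sum_{\text{all }v}\nu_v\max\{0,L_v\}\ge\tfrac12\log d.
\]
Equality forces $L_v=\frac12\log d$ at the archimedean places. Then $\mu_{f,v}$ has dimension $\log d/L_v=2$ by \cite{Mane}, and $f$ is a Latt\`es map by \cite{Zdunik}.

Conversely, a Latt\`es map satisfies $f^*q=\alpha^eq$ for some meromorphic $e$-fold differential $q$. Here $\alpha$ is an algebraic integer whose conjugates have modulus $\sqrt d$. Integrating $\log\|q\|$ against the invariant measure $\mu_{f,v}$ gives $L_v=\log|\alpha|_v$, so $\Lambda(f)=\frac12\log d$.

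For a polynomial, factoring $f'$ gives $L_v=\log|d|_v+\sum_cG_v(c)$, where $G_v$ is the escape rate and $c$ runs over the finite critical points. These are preperiodic, so $G_v(c)=0$ and $\Lambda(f)=\log d$.
\end{proof}

\section{Proof of Proposition \ref{th:local}}\label{sec:local}

We need two lemmas on Galois invariant vectors.

\begin{lemma}\label{th:lattice}
Let $M$ be a henselian valued field containing $(\Qb,|\cdot|_v)$, and let $\cO$ be the valuation ring of $\overline M$. Let $\cL\subset\overline M^N$ be a finitely generated, Galois stable $\cO$-module that spans $\overline M^N$. Then there are invariant vectors $e_1,\dots,e_N\in\cL$ with $p^{3N}\cL\subset\sum_i\cO e_i$.
\end{lemma}

\begin{proof}
We use induction on $N$, the case $N=0$ being trivial. The last coordinates of the vectors in $\cL$ form a principal fractional ideal. So $\cL':=\cL\cap\overline M^{N-1}$ is a direct summand of $\cL$, and it satisfies the hypotheses. Take $e_1,\dots,e_{N-1}$ for $\cL'$, and put $c:=3(N-1)$.

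Choose $x\in\cL$ with last coordinate $b\in\Qb$ such that $p\cL\subset\cL'+\cO x$. Write $x=\sum_{i<N}x_ie_i+(0,\dots,0,b)$. Since $\sigma x-x\in\cL'$ for every $\sigma$, we have $|\sigma x_i-x_i|\le p^c$. Fact \ref{th:Ax} gives $x_i'\in M$ with $|x_i-x_i'|\le p^{c+2}$. Then
\[
e_N:=p^{c+2}x-\sum_{i<N}p^{c+2}(x_i-x_i')e_i
\]
is an invariant vector of $\cL$, and $p^{c+3}\cL\subset\sum_{i\le N}\cO e_i$.
\end{proof}

Let $\bK\supset\bC_p$ be a complete algebraically closed valued field. Let $E_0$ be the completion of $\bK(t)$ for the Gauss norm, and $E$ an algebraic closure of $E_0$. The derivation $\partial:=\dd/\dd t$ has norm $1$ on $E_0$. It extends to $E$, and so defines a linear form on $\Omega_{E/\bQ}$ and on $\Omega_E$.

\begin{lemma}\label{th:Gauss}
If $\omega\in\Omega_E$ is fixed by $\operatorname{Gal}(E/E_0)$, then $|\partial\omega|\le p^3$.
\end{lemma}

\begin{proof}
By Galois descent, the image of $\omega$ in $\Omega_{E/\bQ}$ is a finite sum $\sum a_i\dd z_i$ with $a_i,z_i\in E_0$. Approximating each $z_i$ closely by an element of $\bK(t)$, we write this image as $b\,\dd t+\omega_1+\omega_2$. Here $b\in E_0$, the form $\omega_1$ is an $E_0$-linear combination of differentials $\dd\alpha$ with $\alpha\in\cO_{\bK}$, and $\omega_2$ is an $\cO_{E_0}$-linear combination of differentials of elements of $\cO_{E_0}$. We have $\partial\omega_1=0$ and $|\partial\omega_2|\le1$, so it suffices to show that $|b|\le p^3$.

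The form $\omega_2$ has an obvious invariant lift to $\Omega_E$. So does $\omega_1$, because $\alpha$ has all its $p$-power roots in $\cO_{\bK}$, which makes $\dd\alpha$ infinitely $p$-divisible in $\Omega_{\bK}$. Hence $b\,\dd t$ has an invariant lift $\omega'$.

Choose $e\geq1$ with $p^eb\in\cO_{E_0}$, and $s\in E$ with $s^{p^e}=t$. Then
\[
\omega_0:=(p^eb)\,s^{p^e-1}\dd s
\]
is another lift of $b\,\dd t$. If $\sigma s=\zeta_e^{c(\sigma)}s$, then $\sigma\omega_0-\omega_0=c(\sigma)\,p^eb\,t\,\dd\zeta_e/\zeta_e$. By Fact \ref{th:Fontaine}, the torsion element $\omega_0-\omega'$ is represented by some $\tau\in E$, and
\[
|\sigma\tau-\tau-c(\sigma)bt|\le p\quad\text{for all }\sigma\in\operatorname{Gal}(E/E_0).
\]
Apply Fact \ref{th:Ax} over $E_0(s)$, taking $c(\sigma)=0$. We find $\tau'=\sum_{0\le i<p^e}\tau_is^i$ with $\tau_i\in E_0$ and $|\tau-\tau'|\le p^3$.

The reductions of the $s^i$, for $0\le i<p^e$, are linearly independent over the residue field of $E_0$. So the $s^i$ form an orthonormal basis of $E_0(s)$, and some $\sigma$ has $c(\sigma)=1$. For this $\sigma$,
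\[
p^3\ge|\sigma\tau'-\tau'-bt|=\Bigl|-bt+\sum_{i\ge1}(\zeta_e^i-1)\tau_is^i\Bigr|\ge|b|.\qedhere
\]
\end{proof}

We now prove the proposition. It suffices to bound the limit of $\|\tilde\gamma_i'(0)\|$ along an arbitrary non-principal ultrafilter $\cU$. Below, all limits and the words ``almost all'' refer to $\cU$. Let $\bK$ be the ring of bounded sequences in $\bC_p$ modulo those with limit $0$. It is a complete algebraically closed valued field.

\medskip
\emph{The limit field.} Put $F:=\Qb(X)$, and let $0\ne h\in F$. By genericity, for large $i$ the power series $h\circ\gamma_i$ has no zero in the open unit disc. Its absolute value is therefore constant, bounds all its coefficients, and stays in a compact subset of $(0,\infty)$. Let $\iota(h)$ be the coefficientwise limit of $h(\gamma_i(pt))$. This defines a ring homomorphism
\[
\iota:F\to\bK\langle t\rangle\subset E_0,
\]
and the Gauss norm of $\iota(h)$ equals $|\iota(h)(0)|$.

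We regard $F$ as a subfield of $\bK$ through $h\mapsto\iota(h)(0)$. Then $x:=\lim\gamma_i(0)\in X(F)$ is the generic point of $X$. Let $\Fb$ be the algebraic closure of $F$ in $\bK$, with valuation ring $\cO$, and let $F^h\subset\Fb$ be the henselization of $F$. Since $F^h$ lies in the closure of $F$, the map $\iota$ extends by continuity to $F^h\to\bK\langle t\rangle$. It extends further to an isometric embedding $\Fb\to E$.

Let $\partial_0:\Omega_{\Fb/\bQ}\to\bK$ be the linear form with $\partial_0(\dd h)=\iota(h)'(0)$ for $h\in F$. Fix a transcendence basis $z_1,\dots,z_N$ of $F$. We claim that
\begin{equation}\label{eq:invariant}
|\partial_0\omega|\le p^3\quad\text{for every }\omega\in\Omega_{\Fb}\text{ fixed by }\operatorname{Gal}(\Fb/F^h).
\end{equation}
Indeed, the image of $\omega$ in $\Omega_{\Fb/\bQ}$ is $\sum a_c\dd z_c$ with $a_c\in F^h$. The image of $\omega$ in $\Omega_E$ is fixed by $\operatorname{Gal}(E/E_0)$. By Lemma \ref{th:Gauss}, the series $\sum\iota(a_c)\iota(z_c)'\in\bK\langle t\rangle$ has Gauss norm at most $p^3$. Its value at $0$ is $\partial_0\omega$.

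\medskip
\emph{The module of preimages.} Let $\cM\subset\Omega_{\Fb}$ be generated by the $\dd u$, where $u\in\cO$ runs over the integral ratios of homogeneous coordinates of the points of $f^{-m}(x)\subset X(\Fb)$. This module is finitely generated and stable under $\operatorname{Gal}(\Fb/F^h)$, and its image spans $\Omega_{\Fb/\bQ}$. We show that $p^{A+6}$ kills its torsion.

Evaluation at the points $x_i$ embeds $F$ into the algebraic ultrapower $\Qb^{\,\cU}$, which is an algebraically closed field. Since $|h\circ\gamma_i|$ is constant, $\lim|h(x_i)|=|h|$ for $h\in F$. Extend the embedding to $\Fb$, and write it as $b\mapsto(b^{(i)})$. Then $b\mapsto\lim|b^{(i)}|$ is an absolute value on $\Fb$ extending that of $F$. All such extensions are conjugate, so we may arrange that $\lim|b^{(i)}|=|b|$. In particular, if $b\in\cO$ then $pb^{(i)}$ is integral for almost all $i$.

Let $\Omega^*$ be the ultrapower of $\Omega_{\Qb}$, and let $\dd^*$ be the termwise differential. Make $\operatorname{Hom}_{\bZ}(\cO,\Omega^*)$ an $\cO$-module by $(b\varphi)(c):=\varphi(bc)$. Put
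\[
\Theta(\dd b)(c):=p\cdot(pc)\,\dd^*(pb)\qquad(b,c\in\cO).
\]
The identity $p\,\dd^*(pbb')=(pb)\,\dd^*(pb')+(pb')\,\dd^*(pb)$ shows that this is a derivation in $b$. It therefore defines an $\cO$-linear map $\Theta$ on $\Omega_{\Fb}$.

Let $\dd u$ be one of the generators of $\cM$. For almost all $i$, the number $w:=u^{(i)}$ is a ratio of coordinates of a point of $f^{-m}(x_i)$, and $|w|\le p$. If $|w|\le1$, then $p^A\dd w=0$ by hypothesis. If $|w|>1$, then $p^A\dd(w^{-1})=0$, and
\[
p\,\dd(pw)=-(pw)^2\,\dd(w^{-1}).
\]
In both cases $p^{A+1}\dd(pw)=0$. Hence $p^{A+1}\Theta(\cM)=0$.

On the other hand, $\Theta(\dd\zeta_e/\zeta_e)(1)=p^3\dd\zeta_e/\zeta_e$. For $e=A+6$, this is not killed by $p^{A+1}$, by Fact \ref{th:Fontaine}. Thus $\dd\zeta_{A+6}/\zeta_{A+6}\notin\cM$. The submodules of $\Fb/\mathfrak a$ are totally ordered, so the torsion of $\cM$ lies in $\cO\,\dd\zeta_{A+6}/\zeta_{A+6}$. It is therefore killed by $p^{A+6}$.

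\medskip
\emph{Conclusion.} The module $\cL:=p^{A+6}\cM$ is torsion-free, so it embeds equivariantly in $\Omega_{\Fb/\bQ}=\bigoplus_c\Fb\,\dd z_c$. The invariant vectors given by Lemma \ref{th:lattice} are therefore invariant elements of $\Omega_{\Fb}$. By \eqref{eq:invariant},
\begin{equation}\label{eq:final}
|\partial_0(\dd u)|\le p^{A+3N+9}\quad\text{for every generator }\dd u\text{ of }\cM.
\end{equation}

The point $y:=\lim\tilde\gamma_i(0)\in X(\bK)$ lies in $f^{-m}(x)$. In particular it belongs to $X(\Fb)$ and is generic over $\Qb$. There is a ratio $U$ of homogeneous coordinates such that, for almost all $i$,
\[
|U(\tilde\gamma_i(0))|\le1,\qquad\|\tilde\gamma_i'(0)\|=|(U\circ\tilde\gamma_i)'(0)|.
\]
Write $\dd U=\sum_cw_c\,\dd(z_c\circ f^m)$ with $w_c\in\Qb(X)$, and put $u:=U(y)\in\cO$. Since $y$ is generic, $w_c(\tilde\gamma_i(0))$ tends to $w_c(y)$. Hence
\[
\lim\,(U\circ\tilde\gamma_i)'(0)=\sum_cw_c(y)\lim\,(z_c\circ\gamma_i)'(0)=p^{-1}\partial_0(\dd u).
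\]
By \eqref{eq:final}, $\lim\|\tilde\gamma_i'(0)\|\le p^{A+3N+10}$. This proves Proposition \ref{th:local}.\qed

\end{document}
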